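\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title[Honda--Tate theorem on Shimura varieties]{A Honda--Tate theorem for local systems on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
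\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\Qb}{\breve{\mathbb Q}_p}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sI}{\mathcal I}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\sX}{\mathcal X}
\newcommand{\KK}{\mathsf K}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}

\begin{abstract}
We study the extension of the Honda--Tate theorem to families. We prove that an automorphic $\ell$-adic sheaf on any variety over the good reduction of a Shimura variety of Hodge type, twisted by any constant, comes from a family of abelian varieties as soon as its Frobenius eigenvalues are Weil integers of weight one. On compact Shimura varieties of higher rank with simple, simply connected derived group, the same follows for every semisimple lisse sheaf. The tools are Hasse invariants and formal geometry.
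\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$ and $\ell\neq p$ a prime. By the theorem of Honda and Tate \cite{Ta}, the Frobenius eigenvalues of abelian varieties over $\F_q$ are exactly the Weil $q$-numbers, that is, the algebraic integers all of whose complex absolute values equal $q^{1/2}$. This is the counterpart of Riemann's theorem on Hodge structures of weight one. Riemann's theorem holds in families, and one expects the same here.

Let $X$ be a smooth connected variety over $\F_q$ and $L$ a lisse $\Qlb$-sheaf on $X$. We call $L$ \emph{effective of weight one} if, at every closed point $x$, the eigenvalues of the geometric Frobenius are Weil $\#\kappa(x)$-numbers. We call $L$ \emph{abelian} if, over a dense open subset, it is a direct summand of $R^1a_*\Qlb$ for an abelian scheme $a$. Abelian sheaves are semisimple and effective of weight one.

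\begin{problem}\label{problem}
Is every semisimple lisse sheaf which is effective of weight one abelian?
\end{problem}

A positive answer is predicted by Grothendieck's generalized Tate conjecture, together with the conjecture that pure sheaves are of geometric origin (see Question 1.4 of \cite{Dr}). In rank two it is essentially Conjecture R2 of Krishnamoorthy and P\'al \cite{KP1}. In this paper we solve the problem, in all ranks, for the sheaves which come from Shimura varieties of Hodge type. We work under the following

\begin{assumption}\label{ass}
The prime $p$ is odd, $(G,\sX)$ is a Shimura datum of Hodge type with $G_{\Q_p}$ unramified, and $\KK=\KK_p\KK^p$ is a sufficiently small level with $\KK_p$ hyperspecial.
\end{assumption}

Let $S$ be the special fiber of the integral canonical model \cite{Ki1}. Every representation $W$ of $G_{\bar\Q}$ defines a lisse $\Qlb$-sheaf $\LL(W)$ on $S$. For an $\ell$-adic unit $\alpha\in\bar\Q$ let $\alpha^{\deg}$ be the constant sheaf of rank one on which the Frobenius of $\F_q$ acts by $\alpha$. The main result is this.

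\begin{theorem}[Theorems \ref{main} and \ref{compact}]\label{intro main}
\leavevmode
\begin{itemize}
\item[(i)] Let $f:X\to S$ be any morphism, and let $W$ and $\alpha$ be arbitrary. Then $f^*\LL(W)\otimes\alpha^{\deg}$ is abelian if and only if it is effective of weight one.
\item[(ii)] Suppose that $G^{\der}$ is simply connected, almost simple and anisotropic over $\Q$, and of real rank at least two. Let $X$ be a geometrically connected component of $S$, or a variety of dimension at least two obtained from one by taking successive smooth ample divisors. Then Problem \ref{problem} has a positive answer for every lisse sheaf on $X$.
\end{itemize}
\end{theorem}

Over $\C$, the condition that $W$ have Hodge level one is very restrictive. In characteristic $p$ the Hodge cocharacter is replaced by the generic Newton cocharacter of $X$, which can be much smaller (Corollary \ref{width}). Most of the abelian schemes in the theorem therefore do not arise from morphisms of Shimura data. For instance, on a Shimura curve reduced at a prime of residue degree $r$, the symmetric power $\Sym^{2j}$ has an abelian twist exactly when $2j\le r$. Applied to Siegel varieties, (i) gives a statement about arbitrary abelian schemes: any tensor product of Schur functors of their $H^1$, twisted by a constant, is abelian if it is effective of weight one (Corollary \ref{schur}).

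\begin{remark}
Problem \ref{problem} was solved by Drinfeld for rank two sheaves on curves with infinite monodromy at a puncture, and Krishnamoorthy and P\'al extended this to bases of higher dimension \cite{KP1}, \cite{KP2}. Brommer-Wierig and Lam \cite{BL} used slopes to show that certain local systems do not come from abelian varieties. Particular representations of non-classical kind, such as the seven-dimensional one of $G_2$, were realized in characteristic $p$ by B\"ultel \cite{Bu1}, \cite{Bu2}, by means of exterior powers on unitary Shimura varieties. Exotic correspondences between the Shimura varieties of two inner forms of one group are constructed by Xiao and Zhu \cite{XZ} and by van Hoften and Sempliner \cite{vHS}. The present result differs from these in that $W$ is arbitrary and the condition on it is sharp.

We do not solve Problem \ref{problem} for a general $X$. In particular, we do not treat a summand of $f^*\LL(W)$ which is effective while no twist of $f^*\LL(W)$ is.
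\end{remark}

The last step of our proof follows \cite{KP1}: an abelian scheme on an ample curve, whose $p$-divisible group extends to the ambient variety, is spread out by Serre--Tate theory and algebraized. The difficulty is to find a curve on which the abelian scheme is known to exist. We take it inside the basic locus. There all sheaves are induced from a discrete group of quasi-isogenies, and the abelian scheme can be written down from the classical Honda--Tate theorem. Such a curve need not exist on $S$ itself, but it does after the datum is enlarged.

\begin{theorem}[Lemma \ref{enlarge}, Theorem \ref{curve}]
One can embed $(G,\sX)$ in a datum of Hodge type with the following property. If $Y^*$ is the closure, in the minimal compactification, of an irreducible component of an Ekedahl--Oort stratum of dimension $n\ge2$, then there is a finite morphism $Y^*\to\PP^n$ under which the preimage of some line consists of basic points.
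\end{theorem}

Section \ref{s2} collects what we use about Shimura varieties and makes two reductions. In \S\ref{s3} we cut out the curve by Hasse invariants. Section \ref{s4} contains two general lemmas, one which produces a $p$-divisible group from an $F$-isocrystal and one on algebraization. The abelian scheme is constructed in \S\ref{s5}. In \S\ref{s6} we derive the slope criterion and treat compact Shimura varieties.

\section{Reduction of Shimura varieties of Hodge type and an enlargement of the datum}\label{s2}

Put $k=\bar\F_p$. We write $\WW$ for Witt vectors and $\Qb=\WW(k)[1/p]$, and we fix embeddings of $\bar\Q$ in $\C$, $\Qlb$ and $\bar\Q_p$. Dieudonn\'e theory is contravariant. An $F$-isocrystal is a crystal up to isogeny with a Frobenius isomorphism.

\subsection{Recollections}
Fix a Hodge embedding $G\subset\GSp(V)$ with a $\KK_p$-stable self-dual lattice in $V_{\Q_p}$. Let $A\to S$ be the associated abelian scheme, $\omega$ its Hodge line bundle, $c$ the similitude character, and $G^1=\ker c$. The group $G^1$ is connected, since $c$ pairs to $\pm1$ with the Hodge cocharacter.

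A representation $U$ of $G$ over $\Q$ gives a lisse $\Q_\ell$-sheaf $U_\ell$ and an $F$-isocrystal $U_p$ on $S$ (see \S1.3 of \cite{KMS}). These are tensor functors. They send $V^\vee$ to $H^1(A)$ and $c$ to a Tate object.

\begin{fact}[\S2.3 of \cite{Ki2}]\label{frob}
For each closed point $x$ of $S$ there is a semisimple $\gamma_x\in G(\Q)$ which is conjugate, in $G(\Qlb)$ and in $G(\bar\Q_p)$ respectively, to the $\ell$-adic and to the linearized crystalline Frobenius at $x$.
\end{fact}

An irreducible $W$ occurs in some $V^{\otimes i}\otimes(V^\vee)^{\otimes j}$. Hence the eigenvalues of $\gamma_x$ on $W$ are units away from $p$, and all their complex absolute values equal $\#\kappa(x)^{m/2}$, where $m=j-i$ depends only on $W$.

Let $S^b$ denote the Newton strata of $S_k$, and let $\sI$ be the standard Iwahori subgroup of $G(\Qb)$.

\begin{fact}[\S3 of \cite{SYZ}, \cite{Ni}, \cite{Ha}]\label{strata}
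The Ekedahl--Oort strata $S^w$ of $S_k$ are indexed by certain elements $w=u\tau$ of the extended affine Weyl group. Here $u$ lies in the affine Weyl group, and $\tau$ is a fixed element of length zero whose $\sigma$-conjugacy class is basic.
\begin{itemize}
\item[(i)] The stratum $S^w$ has pure dimension $|w|$, the length of $w$. The Newton class of each of its points meets $\sI w\sI$.
\item[(ii)] For each $b$ there is a stratum $S^w\subset S^b$, with $w=\tau$ if $b$ is basic, such that every geometric point of $S^b$ is related to a geometric point of $S^w$ by a $p$-power quasi-isogeny respecting the $\KK^p$-level structures.
\end{itemize}
\end{fact}

In (ii), $S^w$ is the central leaf attached to a fundamental element, and the quasi-isogeny comes from the product structure of $S^b$.

Let $S^{\min}$ be the minimal compactification of $S_k$, let $S^{\tor}$ be a suitable smooth projective toroidal one, and let $\pi:S^{\tor}\to S^{\min}$ be the projection \cite{MP}. The fibers of $\pi$ are connected, the preimage of the boundary is a divisor, and a power of $\omega$ descends to an ample bundle on $S^{\min}$.

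\begin{fact}[Theorem I.2.5 of \cite{GK}, Theorem 1.2 of \cite{An}]\label{hasse}
The strata $S^w$ extend to strata $T^w$ of $S^{\tor}$ of pure dimension $|w|$. The complement of $T^w$ in its closure $\bar T^w$ is a union of strata of smaller length. On $\bar T^w$ there is a section $h_w$ of a positive power of $\omega$ whose non-vanishing locus is $T^w$.
\end{fact}

The last fact is the uniformization of the basic locus. Let $x_0\in S(k)$ be basic. Let $I$ be the $\Q$-group of quasi-isogenies of $A_{x_0}$ which preserve the $G$-structure, and let $I^1\subset I$ be the subgroup fixing the polarization. The group $I^1(\R)$ is compact.

\begin{fact}[Theorem 3.3.2 of \cite{HP}, \S2.3 of \cite{Ki2}]\label{unif}
\leavevmode
\begin{itemize}
\item[(i)] The actions of $I$ on the cohomology of $A_{x_0}$ identify $I_{\Q_\ell}$ with $G_{\Q_\ell}$ and $I_{\Qb}$ with $G_{\Qb}$. Up to conjugation, both identifications are given by one inner twisting $I_{\bar\Q}\cong G_{\bar\Q}$.
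\item[(ii)] Let $S_0$ be the connected component of the reduced basic locus through $x_0$. There is a connected \'etale Galois covering $M\to S_0$, locally of finite type, whose group $\Gamma$ is a subgroup of $I^1(\Q)$ contained in $\KK^p$ via the level structure at $x_0$. There is a $\Gamma$-equivariant $p$-power quasi-isogeny $A_{x_0}\times M\to A_M$, equal to the identity at a point over $x_0$, which respects the polarizations and the $G$-structures. Thus it trivializes all $U_\ell$ and $U_p$ over $M$.
\end{itemize}
\end{fact}

Here $M$ is a connected component of the reduced Rapoport--Zink space.

\subsection{Two reductions}
Let $\kappa$ be a finitely generated field of characteristic $p$. We call a representation of $\Gal_\kappa$ abelian if it is a summand of $H^1(B_{\bar\kappa},\Qlb)$ for an abelian variety $B$ over $\kappa$. A lisse sheaf on $X$ is abelian if and only if its generic stalk is.

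\begin{lemma}\label{descent}
\leavevmode
\begin{itemize}
\item[(i)] A representation of $\Gal_\kappa$ which becomes abelian over a finite extension of $\kappa$ is abelian.
\item[(ii)] Let $Y$ be a smooth connected variety over a finite field and $B$ an abelian variety over its function field. Suppose that $H^1(B,\Q_\ell)$ extends to a lisse sheaf on $Y$. Then each stalk of this sheaf is the $H^1$ of an abelian variety over the residue field.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A Frobenius twist does not change the Galois representation, so we may assume that the extension is separable. Now take the Weil restriction. Its $H^1$ is an induced representation, and every representation is a summand of the induction of its restriction.

(ii) Choose regular parameters $t_1,\dots,t_e$ at the given point. By the criterion of N\'eron--Ogg--Shafarevich (\S7.4 of \cite{BLR}), $B$ has good reduction at the generic point of $t_1=0$. The $H^1$ of the reduction is the stalk there. Since $t_1=0$ is regular, we can repeat the argument with $t_2,\dots,t_e$.
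\end{proof}

We shall need the following condition on the datum:
\begin{itemize}
\item[$(*)$] every Ekedahl--Oort stratum of dimension at most one is basic, and the boundary of $S^{\min}$ has codimension at least three.
\end{itemize}

\begin{lemma}\label{enlarge}
There is an embedding $(G,\sX)\subset(G',\sX')$ of data satisfying Assumption \ref{ass} such that $(G',\sX')$ satisfies $(*)$ and every representation of $G_{\bar\Q}$ extends to $G'_{\bar\Q}$. After shrinking $\KK^p$, it induces a morphism $S\to S'$ compatible with the sheaves $\LL(W)$.
\end{lemma}

\begin{proof}
The automorphism $\theta=\mathrm{Ad}(\tau)\circ\sigma$ permutes the finite set of simple affine reflections of $G$. Choose $r\ge3$ such that $\theta^r$ is the identity on this set. Let $F$ be a totally real field of degree $r$ in which $p$ is inert, and which is linearly disjoint from a Galois splitting field of $G$. Put
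\[
G'=\Res_{F/\Q}G_F\times_{\Res_{F/\Q}G^{\mathrm{ab}}_F}G^{\mathrm{ab}},
\]
and let $\sX'$ be the conjugacy class of the diagonal image of $\sX$. The group $G'$ acts on $V\otimes F$ with the trace form by rational similitudes, so the datum is of Hodge type. The same formula over $\Z_p$ gives a reductive model containing that of $G$. The morphism $S\to S'$ comes from the extension property of canonical models. An embedding $F\to\bar\Q$ gives a retraction $G'_{\bar\Q}\to G_{\bar\Q}$, so representations extend.

The simple affine reflections of $G'$ are the pairs $(s,i)$, where $s$ is one for $G$ and $i\in\Z/r$. We have $\tau'=(\tau,\dots,\tau)$, and $\theta'(s,i)=(\theta s,i+1)$. Since $\theta^r=1$, each $\theta'$-orbit has exactly one element for each $i$. It therefore generates a finite group, and defines a $\theta'$-stable parahoric subgroup $P$. An element $w$ of length at most one satisfies $\sI'w\sI'\subset P\tau'$ for such a $P$, or for $P=\sI'$. By Lang's theorem all elements of $P\tau'$ are $\sigma$-conjugate to $\tau'$. So $S'^w$ is basic by Fact \ref{strata}(i).

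Finally, the $\Q$-simple factors of the adjoint group of $G'$ are the groups $\Res_{F/\Q}H_F$, for the $\Q$-simple factors $H$ of the adjoint group of $G$. The symmetric domain of such a factor is the $r$-th power of that of $H$. A proper rational boundary component is proper in each of the $r$ copies. Hence the boundary has codimension at least $r$.
\end{proof}

\section{Hasse invariants and a complete intersection curve in the basic locus}\label{s3}

Assume $(*)$ in this section. Let $T_j\subset S^{\tor}$ be the union of the strata of length at most $j$, with its reduced structure. It is closed and has dimension at most $j$.

\begin{lemma}\label{fibers}
Each fiber of $\pi$ lies in a single stratum, and $T_1$ does not meet the boundary.
\end{lemma}

\begin{proof}
Let $\Phi$ be an irreducible component of a fiber, and let $T^w$ contain its generic point. A power of $\omega$ is trivial on $\Phi$, so a power of $h_w$ is a nonzero function on the proper variety $\Phi$. It is constant, and so $\Phi\subset T^w$. The first claim follows, as the fibers are connected.

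Put $d=\dim S$. A boundary point of $S^{\tor}$ lies on a boundary divisor, of dimension $d-1$, whose image has dimension at most $d-3$. So its fiber has dimension at least two and cannot lie in $T_1$.
\end{proof}

\begin{lemma}\label{sections}
For each $j\ge1$ there is a section $s_j$ of a positive power of $\omega$ on $S^{\min}$ whose zero locus on $\pi(T_j)$ is $\pi(T_{j-1})$.
\end{lemma}

\begin{proof}
Replace the $h_w$ with $|w|=j$ by powers of a common weight. Together with the zero section on $T_{j-1}$ they form a section $h$ on
\[
T_{j-1}\sqcup\coprod_{|w|=j}\bar T^w .
\]
The map from this scheme to $T_j$ is finite, and is an isomorphism over $T_j\setminus T_{j-1}$. The zero locus of $h$ is the preimage of $T_{j-1}$. A high power of $h$ therefore lies in the conductor and descends to $T_j$.

By Lemma \ref{fibers}, $T_j\to\pi(T_j)$ has connected fibers. The finite part of its Stein factorization is thus a universal homeomorphism, and a further $p$-power of $h$ descends to $\pi(T_j)$. By ampleness, a power of this section lifts to $S^{\min}$.
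\end{proof}

\begin{theorem}\label{curve}
Let $Y^*\subset S^{\min}$ be the closure of an irreducible component of $S^w$, where $n=|w|\ge2$. There is a finite surjective morphism $Y^*\to\PP^n_k$ such that the preimage $Z$ of some line is contained in the basic locus of $S_k$.
\end{theorem}

\begin{proof}
We have $Y^*\subset\pi(T_n)$. By Lemma \ref{sections}, the common zero locus of $s_2,\dots,s_n$ on $Y^*$ is $Z=Y^*\cap\pi(T_1)$. It has dimension at most one. It lies in $S_k$ by Lemma \ref{fibers}, and is basic by $(*)$.

After passing to powers, the $s_j$ have a common weight, and there are two more sections $t_0,t_1$ of that weight without common zero on $Z$. The morphism $(t_0:t_1:s_2:\cdots:s_n)$ is finite because $\omega$ is ample. It is surjective because $\dim Y^*=n$.
\end{proof}

\section{Dieudonn\'e lattices and algebraization}\label{s4}

The two lemmas of this section do not involve Shimura varieties.

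\subsection{From an $F$-isocrystal to a $p$-divisible group}

\begin{lemma}\label{lattice}
Let $Y^*$ be an irreducible projective variety over $k$, let $Y\subset Y^*$ be a dense open subset, and let $Z\subsetneq Y^*$ be closed. Let $\sT$ be a crystal of finite locally free modules on $Y$ such that $\sT[1/p]$ has the structure of an $F$-isocrystal. Let $\sE=e\,\sT[1/p]$ be a direct summand of this $F$-isocrystal whose generic slopes lie in $[0,1]$. Then there are
\begin{itemize}
\item[(a)] a smooth irreducible projective variety $Y'$ and a generically finite surjection $g:Y'\to Y^*$, such that $g^{-1}(Z)_{\mathrm{red}}$ is a normal crossings divisor, and
\item[(b)] a $p$-divisible group $\sG$ on $g^{-1}(Y)$ with $\DD(\sG)[1/p]\cong g^*\sE$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find a lattice over a perfection. Let $\Omega$ be an algebraic closure of $k(Y)$. By the hypothesis on the slopes, there is a $\WW(\Omega)$-lattice $N_\Omega$ in the fiber of $\sT[1/p]$ over $\Omega$ which is stable under $e$, and such that $eN_\Omega$ is stable under $F$ and $pF^{-1}$. After scaling, $p^a\sT_\Omega\subset N_\Omega\subset\sT_\Omega$ for some $a$.

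Cover $Y$ by finitely many affine open sets $Y_i$ on which the value of $\sT$ on $\WW(\sO(Y_i)^{\perf})$ is free, and choose bases. The functor on perfect rings $R$ which classifies finite projective submodules of $\WW(R)^{\mathrm{rk}\,\sT}$, containing $p^a\WW(R)^{\mathrm{rk}\,\sT}$ and of given colength, is the perfection of a projective variety $\mathrm{Gr}$ (\S8 of \cite{BS}). So $N_\Omega$ defines an $\Omega$-point of $Y^*\times\prod_i\mathrm{Gr}$. Its closure is projective and generically finite over $Y^*$. By \cite{dJ2} this closure has a smooth projective alteration $Y_1$ in which the preimage of $Z$ is supported on a normal crossings divisor.

Over the perfection of the preimage of $Y_i$ we now have a finite projective lattice with generic fiber $N_\Omega$. For a perfect subring $R\subset\Omega$ one has $\WW(R)[1/p]\cap\WW(\Omega)=\WW(R)$. Hence this lattice is the intersection of $N_\Omega$ with the value of $\sT[1/p]$. It follows that these lattices glue to a lattice $N$, that $N$ is stable under $e$, and that $eN$ is stable under $F$ and $pF^{-1}$.

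We now descend to a finite level. Let $\mathrm{Spec}\,R$ be an affine open subset of $Y_1$ lying over $Y$, and let $\tilde R$ be a $p$-adically complete lift of $R$ with a Frobenius lift $\varphi$. The ring $\WW(R^{\perf})$ is the $p$-adic completion of the direct limit of
\[
\tilde R_0\xrightarrow{\varphi}\tilde R_1\xrightarrow{\varphi}\tilde R_2\xrightarrow{\varphi}\cdots,\qquad\tilde R_j=\tilde R,
\]
and it is faithfully flat over each $\tilde R_j$. The module $N/p^a\sT$ is finitely generated. So for some $j$ there is a submodule
\[
p^a\,\sT(\tilde R_j)\subset N_j\subset\sT(\tilde R_j)
\]
with $N_j\otimes\WW(R^{\perf})=N$. It is finite projective by faithful flatness.

The differential of $\varphi^a$ is divisible by $p^a$. So the connection of $\sT(\tilde R_{j+a})$ maps the image of $N_j$ into $p^a\sT(\tilde R_{j+a})\otimes\Omega^1$. Hence $N_j\otimes\tilde R_{j+a}$ is stable under the connection, and defines a locally free subcrystal of $\sT$ over $R^{1/p^{j+a}}$.

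Take the same $j$ for all members of a finite affine cover, and let $Y'\to Y_1$ be the $(j+a)$-th Frobenius cover. By faithful flatness a subcrystal is determined by its value on $\WW(R^{\perf})$. So the local subcrystals glue, and the summand cut out by $e$ is a Dieudonn\'e crystal. As $Y'$ is smooth, it is the crystal of a $p$-divisible group, by Main Theorem 1 of \cite{dJ1}.
\end{proof}

\subsection{Formal functions along the preimage of a line}

\begin{lemma}\label{algebraize}
Let $Y'$ be a smooth irreducible projective variety over $k$ with a surjective morphism to $\PP^n$, where $n\ge2$. Let $Z'$ be the reduced preimage of a line and $\hat Y'$ the completion of $Y'$ along $Z'$.
\begin{itemize}
\item[(i)] The scheme $Z'$ is connected, and $\pi_1(Z')\to\pi_1(O)$ is surjective for every open set $O\supset Z'$.
\item[(ii)] Every morphism from $\hat Y'$ to a quasi-projective $k$-scheme is the restriction of a morphism defined on an open neighborhood of $Z'$.
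\end{itemize}
\end{lemma}

\begin{proof}
We use Theorems 2.7 and 3.3 of \cite{HM}. They imply that, for every irreducible variety with a proper surjective morphism to $\PP^n$, the ring of formal rational functions along the preimage of a line equals the function field. In particular the preimage is connected.

Apply this to $Y'$, and to the normalization of $Y'$ in any connected finite \'etale cover of $O$. This gives (i).

For (ii), embed the target in a projective space. The ratios of the coordinates are formal rational functions, hence rational functions on $Y'$. Some such system of ratios is formally regular at any given point of $Z'$, and is then regular there by faithful flatness of completion. The resulting morphism satisfies the equations of the target, because it does so formally. On a neighborhood of $Z'$ it also satisfies the open conditions.
\end{proof}

\section{Construction of the abelian scheme}\label{s5}

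This section proves the following

\begin{theorem}\label{main}
Under Assumption \ref{ass}, let $X$ be a smooth connected variety over $\F_q$ and $f:X\to S$ a morphism. If $L=f^*\LL(W)\otimes\alpha^{\deg}$ is effective of weight one, then it is abelian.
\end{theorem}

\subsection{Passage to a leaf}
Let $\kappa$ be the function field of $X$. By Lemma \ref{descent}(i) we may replace $\kappa$ by finite extensions. In particular we may shrink $\KK^p$, and enlarge $\F_q$ while replacing $\alpha$ by the corresponding power. We may assume that $W$ is irreducible and, by Lemma \ref{enlarge}, that $(*)$ holds.

Choose a number field $K\subset\bar\Q$ which contains $\alpha$ and over which $W$ has a model $U$. We regard $U$ as a representation over $\Q$ with an action of $K$. Thus $\LL(W)=U_\ell\otimes_{K\otimes\Q_\ell}\Qlb$, and $U_p=\bigoplus_{v\mid p}U_v$ according to the places of $K$. Shrink $\KK^p$ so that it stabilizes a lattice $\Lambda\subset U\otimes\Q_\ell$ and acts trivially on $\Lambda/\ell^2\Lambda$. Enlarging $K$ later only replaces $U$ and $\Lambda$ by direct powers.

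Let $b$ be the Newton class of the generic point of $X$, and choose $S^w\subset S^b$ as in Fact \ref{strata}(ii). After a finite extension of $\kappa$ there is a point $y\in S^w(\kappa)$ such that the generic stalk of $L$ is $y^*\LL(W)\otimes\alpha^{\deg}$. We must show that this representation is abelian.

If $b$ is basic, then $y$ factors through a closed point. The representation is then constant and semisimple, and the classical Honda--Tate theorem applies.

From now on $b$ is not basic. Then $n=|w|\ge2$ by $(*)$. Let $Y^*$ be the closure of a component of $S^w$ containing $y$, put $Y=Y^*\cap S_k$, and take $Z\subset Y$ as in Theorem \ref{curve}. The curve $Z$ is connected, by the theorems of \cite{HM} quoted in Lemma \ref{algebraize}. Fix $x_0\in Z(k)$ and let $I$, $S_0$, $M$, $\Gamma$ be as in Fact \ref{unif}. Then $Z\subset S_0$.

Enlarge $\F_q$ so that $x_0$ and all endomorphisms of $A_{x_0}$ are defined over it. The Frobenius of $x_0$ commutes with $I$, so it is central in $G$ by Fact \ref{unif}(i). It acts on $U$ by a scalar $\chi\in K$. Put
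\[
\beta=\alpha\chi,\qquad a_v=v(\alpha)/v(q)\quad(v\mid p).
\]

\begin{lemma}\label{slopes}
At every point of $Y$ the slopes of $U_v$ lie in $[-a_v,1-a_v]$. Moreover $\beta$ is a Weil $q$-number.
\end{lemma}

\begin{proof}
Choose a closed point $x$ of $X$, of degree $e$, whose image lies in $S^b$. By Fact \ref{frob}, the slopes of $U_v$ there are the numbers $v(\lambda)/v(q^e)$. Here $\lambda$ runs through the eigenvalues of the Frobenius of $x$ on $W$, and $v$ is extended to $\bar\Q$. By hypothesis $\alpha^e\lambda$ is an algebraic integer, and so is its complex conjugate $q^e/(\alpha^e\lambda)$. This gives the bounds on $S^b$. They hold on all of $Y$ by the specialization theorem of Grothendieck and Katz \cite{Ka}.

The same point $x$ shows that $\alpha$ is a unit away from $p$, with all absolute values equal to $q^{(1-m)/2}$, where $m$ is the weight of $W$. So $\beta$ is a unit away from $p$, with all absolute values equal to $q^{1/2}$. The bounds at $x_0$ give $v(\beta)\ge0$ for all $v\mid p$.
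\end{proof}

\subsection{An abelian variety and an $F$-isocrystal}
Through the inner twisting, $W$ corresponds to an irreducible representation of $I_{\bar\Q}$. Enlarge $K$ so that this has a model $W_I$ over $K$, of dimension $d$ say.

By the Honda--Tate theorem there is an abelian variety over $\F_q$ with Frobenius $\beta$. A suitable power $B_1$ of it has an action of $K$ which extends that of $\Q(\beta)$. Put $B_0=B_1^d$. The group $I$ acts on $B_0$ by quasi-isogenies, through $\mathrm{GL}_d(K)$, in such a way that
\[
H^1(B_0)=W_I\otimes_KH^1(B_1)
\]
in $\ell$-adic and in crystalline cohomology over $k$. Define
\[
N_\ell=\Hom_{I,K}\big(U_{\ell,x_0},H^1(B_0,\Q_\ell)\big),\qquad
N_p=\Hom_{I,K}\big(U_{p,x_0},H^1_{\mathrm{crys}}(B_0)[1/p]\big).
\]
By Fact \ref{unif}(i), the fibers $U_{\ell,x_0}$ and $U_{p,x_0}$ are the scalar extensions of $W_I$ as representations of $I$. Since $W_I$ is absolutely irreducible, evaluation gives $I$-equivariant isomorphisms, compatible with Frobenius,
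\begin{equation}\label{fiber}
U_{\ell,x_0}\otimes_{K\otimes\Q_\ell}N_\ell\cong H^1(B_0,\Q_\ell),\qquad
U_{p,x_0}\otimes_{K\otimes\Qb}N_p\cong H^1_{\mathrm{crys}}(B_0)[1/p].
\end{equation}
The module $N_\ell$ is free and nonzero over $K\otimes\Q_\ell$, and the Frobenius acts on it by $\beta/\chi=\alpha$. Likewise the $v$-part of the isocrystal $N_p$ is isoclinic of slope $a_v$.

As $\Gamma\subset\KK^p$, we may change $B_0$ by an isogeny so that $\Gamma$ stabilizes its prime-to-$p$ Tate module and $H^1(B_0,\Z_\ell)$ is a direct power of $\Lambda$. Then $\Gamma$ acts trivially on $B_0[\ell^2]$.

Now define an $F$-isocrystal on $S_k$ by
\[
\sE=U_p\otimes_{K\otimes\Qb}N_p .
\]
By Lemma \ref{slopes} its slopes on $Y$ lie in $[0,1]$. By Fact \ref{unif}(ii) and \eqref{fiber}, its pullback to $M$ is $\Gamma$-equivariantly isomorphic to the constant $F$-isocrystal $H^1_{\mathrm{crys}}(B_0)[1/p]$.

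\begin{lemma}\label{polarization}
There is an $I^1$-invariant polarization $\lambda_0$ of $B_0$. There is also a perfect pairing of $F$-isocrystals $\sE\otimes\sE\to\sO(-1)$ on $S_k$ whose pullback to $M$ is the constant pairing given by $\lambda_0$.
\end{lemma}

\begin{proof}
The compact group $I^1(\R)$ preserves the ample cone in $\mathrm{NS}(B_0)\otimes\R$. By averaging, it has a fixed point in this open cone. As $I^1$ is connected, the fixed subspace of $I^1(\R)$ is that of $I^1$, and is defined over $\Q$. This gives $\lambda_0$.

Regard $\sE\otimes\sE$ as a summand of $(U\otimes U)_p\otimes N_p\otimes N_p$. The pairing of $\lambda_0$ is a Frobenius-equivariant form on the fiber of the latter at $x_0$. It is invariant under $I^1_{\Qb}=G^1_{\Qb}$. So it factors through the fiber of
\[
\big((U\otimes U)_{G^1}\big)_p\otimes N_p\otimes N_p,
\]
where the subscript $G^1$ denotes coinvariants. The coinvariants are a sum of powers of $c$, so this $F$-isocrystal is constant. Hence the form extends to $S_k$.

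The extension is constant on $M$, because the trivialization there respects the $G$-structure and the polarization. It is perfect everywhere on the connected component of $x_0$, since it is so at $x_0$. On any other component $\sE$ is self-dual as well: the form is a $G^1$-invariant perfect pairing, and the construction transports it by the same tensor functor.
\end{proof}

\subsection{The abelian scheme along the basic curve}
The representation $U$ is a summand of a sum of tensor constructions on $V$. So $\sE$ is a summand of an $F$-isocrystal with a locally free lattice, and Lemma \ref{lattice} applies to $\sE|_Y$. We obtain $g:Y'\to Y^*$ and a $p$-divisible group $\sG$ on $Y'^\circ=g^{-1}(Y)$.

By Lemma \ref{polarization} and \cite{dJ1} there is a quasi-isogeny $\lambda:\sG\to\sG^\vee$ inducing the pairing on $\sE$. Multiplying $\lambda$ and $\lambda_0$ by the same power of $p$, we may assume that $\lambda$ is an isogeny. Put
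\[
Z'=g^{-1}(Z)_{\mathrm{red}},\qquad\tilde Z=Z'\times_{S_0}M .
\]
Then $\tilde Z\to Z'$ is an \'etale $\Gamma$-torsor.

\begin{proposition}\label{onZ}
There is a polarized abelian scheme $B$ over $Z'$, with a level $\ell^2$ structure, such that
\begin{itemize}
\item[(i)] $B[p^\infty]$ with its polarization is isomorphic to $(\sG,\lambda)|_{Z'}$;
\item[(ii)] there is a $\Gamma$-equivariant $p$-power quasi-isogeny $B_0\times\tilde Z\to B_{\tilde Z}$.
\end{itemize}
In particular $H^1(B/Z',\Q_\ell)\cong(U_\ell\otimes_{K\otimes\Q_\ell}N_\ell)|_{Z'}$.
\end{proposition}

\begin{proof}
Over $\tilde Z$, the $F$-isocrystals of $\sG$ and of $B_0[p^\infty]$ are isomorphic, compatibly with $\Gamma$ and with the pairings. The scheme $\tilde Z$ is locally of finite type with normal crossings, so it is an excellent local complete intersection. Over such schemes the Dieudonn\'e functor is fully faithful \cite{dJM}. We therefore get a $\Gamma$-equivariant quasi-isogeny
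\[
\iota:B_0[p^\infty]\times\tilde Z\to\sG_{\tilde Z},
\]
under which $\lambda_0$ corresponds to $\lambda$.

Locally on $\tilde Z$, some multiple $p^i\iota$ is an isogeny. Dividing $B_0\times\tilde Z$ by its kernel gives an abelian scheme with $p$-divisible group $\sG$. These glue to an abelian scheme $\tilde B$, with a $p$-power quasi-isogeny $B_0\times\tilde Z\to\tilde B$ inducing $\iota$.

A quasi-isogeny of abelian schemes is a homomorphism if it is integral on all $\ell'$-divisible groups, $\ell'=p$ included. Hence $\lambda_0$ induces a polarization of $\tilde B$. For the same reason $\Gamma$ acts on $\tilde B$ by isomorphisms. This action preserves the polarization, and also the level structure coming from a basis of $B_0[\ell^2]$.

Let $\sA$ be the fine moduli scheme over $k$ of polarized abelian varieties of the relevant dimension and degree with level $\ell^2$ structure. It is quasi-projective \cite{Mu}. The classifying morphism $\tilde Z\to\sA$ is $\Gamma$-invariant, so it descends to $Z'$. This defines $B$. The equivariant isomorphism $\tilde B[p^\infty]\cong\sG_{\tilde Z}$ descends too, which gives (i) and (ii).

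By (ii), $H^1(B/Z',\Q_\ell)$ is the local system attached to the representation $H^1(B_0,\Q_\ell)$ of $\Gamma$. So is $U_\ell\otimes N_\ell$, by Fact \ref{unif}(ii) and \eqref{fiber}.
\end{proof}

\subsection{Algebraization and specialization}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\hat Y'$ be the completion of $Y'$ along $Z'$. By the Serre--Tate theorem, $(\sG,\lambda)$ determines compatible lifts of the polarized abelian scheme $B$ to all infinitesimal neighborhoods of $Z'$. The level structure lifts uniquely. We obtain a morphism $\hat Y'\to\sA$.

By Theorem \ref{curve}, $Z'$ is the preimage of a line under the surjection $Y'\to Y^*\to\PP^n$. So by Lemma \ref{algebraize}(ii), $B$ extends to an abelian scheme over an open set $O$ with $Z'\subset O\subset Y'^\circ$. By Lemma \ref{algebraize}(i), the isomorphism of Proposition \ref{onZ} extends to an isomorphism
\begin{equation}\label{iso}
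H^1(B/O,\Q_\ell)\cong(U_\ell\otimes_{K\otimes\Q_\ell}N_\ell)|_O
\end{equation}
of lisse sheaves over $k$.

Choose a point of $\tilde Z$ over the base point of $M$, and let $z\in Z'(k)$ be its image. At $z$, the isomorphism \eqref{iso} is the composite of \eqref{fiber} and the map induced by a quasi-isogeny $B_0\to B_z$. Enlarge $\F_q$ so that $Y'$, $g$, $O$, $B$, $z$ and this quasi-isogeny are all defined over it. Then \eqref{iso} commutes with the Frobenius of $z$. Since $\pi_1(O_{\F_q})$ is topologically generated by $\pi_1(O_k)$ and this Frobenius, \eqref{iso} is an isomorphism over $\F_q$.

The Frobenius acts on $N_\ell$ by $\alpha$. So the right side of \eqref{iso}, tensored with $\Qlb$, has $g^*\LL(W)\otimes\alpha^{\deg}$ as a direct summand. That side is lisse on all of $Y'^\circ$. By Lemma \ref{descent}(ii), every stalk of $g^*\LL(W)\otimes\alpha^{\deg}$ on $Y'^\circ$ is abelian.

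Finally, after a finite extension of $\kappa$ the point $y$ lifts to $Y'^\circ$. Hence $y^*\LL(W)\otimes\alpha^{\deg}$ is abelian.
\end{proof}

\section{A slope criterion and compact Shimura varieties}\label{s6}

\subsection{The criterion}
Let $f:X\to S$ be as before, and let $\nu$ be the Newton cocharacter at the generic point of $X$. The \emph{width} of a representation of $G_{\bar\Q}$ is the difference between the largest and the smallest weight of $\nu$ on its extension to $\bar\Q_p$.

\begin{corollary}\label{width}
Let $W$ be irreducible. The following are equivalent.
\begin{itemize}
\item[(i)] After a finite extension of $\F_q$, there is an $\alpha$ such that $f^*\LL(W)\otimes\alpha^{\deg}$ is abelian.
\item[(ii)] Every Galois conjugate of $W$ has width at most one.
\end{itemize}
\end{corollary}

\begin{proof}
Choose a closed point $x$ of $X$ with the generic Newton class. We may assume that it is rational over $\F_q$. Let $E$ be a Galois CM field containing the Frobenius eigenvalues $\lambda_i$ of $f^*\LL(W)$ at $x$. They satisfy $\lambda_i\bar\lambda_i=q^m$. For a place $v\mid p$ of $E$, let $m_v$ and $M_v$ be the least and the greatest of the numbers $v(\lambda_i)/v(q)$. The differences $M_v-m_v$ are the widths of the conjugates of $W$. Abelian varieties have slopes in $[0,1]$, so (i) implies (ii).

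Conversely, put $a_v=(1-m_v-M_v)/2$. Since $m_{\bar v}=m-M_v$, we have $a_v+a_{\bar v}=1-m$. By finiteness of the class group there are an integer $e\ge1$ and an element $u\in E^\times$, a unit away from $p$, with $v(u)=e\,a_v\,v(q)$ for all $v\mid p$. Choose $\alpha$ with
\[
\alpha^{2e}=q^{e(1-m)}\,u/\bar u .
\]
Then $\alpha$ is a unit away from $p$, its absolute values are $q^{(1-m)/2}$, and $v(\alpha)/v(q)=a_v$. If (ii) holds, all slopes of $f^*\LL(W)\otimes\alpha^{\deg}$ at $x$ lie in $[0,1]$. By Fact \ref{frob} and specialization, the same holds at every closed point. So the sheaf is effective of weight one, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{schur}
Let $p$ be odd, let $A_1,\dots,A_s$ be abelian schemes over $X$, and let $\mathbb S_1,\dots,\mathbb S_s$ be Schur functors. If
\[
\mathbb S_1H^1(A_1/X,\Qlb)\otimes\cdots\otimes\mathbb S_sH^1(A_s/X,\Qlb)\otimes\alpha^{\deg}
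\]
is effective of weight one, then it is abelian.
\end{corollary}

\begin{proof}
After a finite extension of the function field, each $A_i$ is isogenous to a principally polarized abelian variety with level structure. Apply Theorem \ref{main} to the subgroup of $\prod_i\GSp_{2\dim A_i}$ on which the similitude characters agree, and use Lemma \ref{descent}(i).
\end{proof}

\begin{example}
Let $S$ be the reduction of a Shimura curve of Mumford's type, attached to a quaternion algebra over a totally real field, at a good prime $\mathfrak p$ of residue degree $r$. By \S3 of \cite{SZ}, a rank two tensor factor of $H^1$ has generic slopes $0$ and $1/r$ at the $p$-adic embeddings inducing $\mathfrak p$, and has a single slope at the others. Let $W_j$ be the representation $\Sym^{2j}\otimes\det^{-j}$ of one simple factor of the adjoint group. Its conjugates have width $2j/r$ or $0$, and the first value occurs. So $\LL(W_j)\otimes(q^{1/2})^{\deg}$ is abelian if and only if $2j\le r$.
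\end{example}

\subsection{All local systems on a compact Shimura variety}

\begin{theorem}\label{compact}
Under Assumption \ref{ass}, suppose that $G^{\der}$ is simply connected, almost simple and anisotropic over $\Q$, and of real rank at least two. Let $S^\circ$ be a geometrically connected component of $S$, defined over $\F_q$. Let $X$ be $S^\circ$, or a variety of dimension at least two obtained from $S^\circ$ by taking successive smooth ample divisors. Then every semisimple lisse $\Qlb$-sheaf $L$ on $X$ which is effective of weight one is abelian.
\end{theorem}

\begin{proof}
The integral model is smooth and projective \cite{MP}. The corresponding complex component has as fundamental group an arithmetic subgroup $\Delta\subset G^{\der}(\Q)$. By the specialization theorem for fundamental groups, $\Delta$ maps to $\pi_1(S^\circ_k)$ with dense image. By Grothendieck's Lefschetz theorem, $\pi_1(X_k)=\pi_1(S^\circ_k)$. So $L$ gives a representation of $\Delta$ over $\Qlb$.

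By Margulis's superrigidity theorem (Chapter VIII of \cite{Ma}), this representation agrees with an algebraic representation of $G^{\der}$ on a subgroup of finite index in $\Delta$. Let $W_1,\dots,W_t$ be the distinct irreducible constituents of the algebraic representation. Extend each of them to $G_{\bar\Q}$, by extending its central character. The closure in $\pi_1(X_k)$ of a subgroup of finite index in $\Delta$ is open. Hence there is a finite \'etale cover $X'\to X$, geometrically connected over a finite extension of $\F_q$, on which $L$ is geometrically a direct sum of copies of the $\LL(W_i)$.

Subgroups of finite index in $\Delta$ are Zariski dense in $G^{\der}$. So the $\LL(W_i)$ are geometrically irreducible and pairwise non-isomorphic on $X'$. Therefore
\[
L|_{X'}=\bigoplus_i\LL(W_i)\otimes\Hom_{X'_k}(\LL(W_i),L).
\]
As $L|_{X'}$ is semisimple, the Frobenius acts semisimply on the multiplicity spaces. Its eigenvalues there are algebraic, since those on $L$ and on the $\LL(W_i)$ are. Thus $L|_{X'}$ is a direct sum of sheaves $\LL(W_i)\otimes\alpha^{\deg}$, each effective of weight one. They are abelian by Theorem \ref{main}. So $L$ is abelian by Lemma \ref{descent}(i).
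\end{proof}

\begin{example}
Let $G$ be a unitary similitude group in $n=a+b$ variables for a CM extension of a totally real field $F_0$ of degree $r\ge2$. Suppose that the signature is $(a,b)$ at one real place, with $a,b\ge2$, and definite at the others. Suppose also that $p$ is inert in $F_0$ and that the prime above it splits in the CM extension. Theorem \ref{compact} applies to $G$.

The generic Newton cocharacter is the Galois average of the Hodge cocharacter \cite{Wo}. On each factor $\mathrm{SL}_n$ of $G^{\der}_{\bar\Q}$ it is therefore $1/r$ times the $a$-th or the $b$-th fundamental coweight. By Corollary \ref{width}, the representation of one factor with highest weight $\sum_jm_j\varpi_j$ has an abelian twist if and only if
\[
\sum_jm_j\min(j,\,n-j,\,a,\,b)\le r .
\]
Over $\C$, the condition of Hodge level at most one is the same inequality with $1$ in place of $r$.
\end{example}

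\end{document}
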